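\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}

\title{On compact Ricci shrinkers of positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We construct non-Einstein Ricci shrinkers of positive sectional curvature on $\HP^n$ for all large $n$. We also construct compact seven-dimensional Ricci shrinkers of arbitrarily large diameter.
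\end{abstract}
\tableofcontents

\section{Introduction}

A Ricci shrinker is a complete Riemannian manifold $(M,g)$ with a function $f$ such that
\begin{equation}\label{eq:shrinker}
 \Ric+\nabla^2f=\lambda g,\qquad \lambda>0.
\end{equation}
Compact shrinkers are fixed points of the Ricci flow modulo scaling and diffeomorphisms. They are Einstein in dimensions two and three \cite{Ham,Ivey}. The classical non-Einstein examples, due to Koiso \cite{Koiso}, Cao \cite{Cao96} and Wang--Zhu \cite{WZhu}, are K\"ahler. Two basic questions ask how far a compact shrinker can be from an Einstein manifold.

The first is whether positive curvature forces a shrinker to be Einstein. Hamilton conjectured this for positive curvature operator, and the conjecture follows from the work of B\"ohm--Wilking \cite{BW}. Brendle--Schoen \cite{BS} obtained the same conclusion under strict $1/4$-pinching. Munteanu--Wang \cite{MW17} proved that a shrinker of positive sectional curvature is compact. To our knowledge, it has remained open whether such a shrinker must be Einstein; see \cite{Cao10,ELM} for this circle of problems.

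The second is whether Myers' theorem holds for compact shrinkers. Fix $\lambda=1/2$. Futaki--Sano \cite{FS} gave a universal lower bound for the diameter in the non-Einstein case. Munteanu--Wang \cite{MW15} gave an upper bound in terms of the dimension and the injectivity radius, and left open whether the dimension alone suffices.

Both questions are related to the rigidity of generalized cylinders $N\times\R^d$, since one may try to build a compact shrinker by closing up a cylinder at a large distance. The theorems of Li--Wang \cite{LW}, Colding--Minicozzi \cite{CM}, Li--Zhang \cite{LZ} and Fang--Li \cite{FL} exclude this near a fixed cylinder with rigid Einstein factor; see also \cite{Li} for tangent flows. Behind the theorem of \cite{FL} lies a quadratic obstruction of definite sign. We show that a slight twisting of the Euclidean factor over $N$ can cancel this obstruction. As a result, both questions have negative answers.

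\begin{theorem}[Positive sectional curvature]\label{thm:main}
For every integer $k\ge1$ there are constants $n_k$ and $C_k$ with the following property. If $n\ge n_k$, then $\HP^n$ carries an $\Sp(k)\times\Sp(n+1-k)$-invariant Ricci shrinker $(g,f)$ which is not Einstein and which, after scaling, satisfies
\begin{equation}\label{eq:pinching}
 \frac1{\sqrt3}-\frac{C_k}n\le\sec_g\le4\sqrt3+\frac{C_k}n.
\end{equation}
The minimum set of $f$ is $\HP^{k-1}$.
\end{theorem}

Thus there are $\delta$-pinched non-Einstein shrinkers for every $\delta<1/12$. On a compact manifold the metric determines $f$ up to a constant, so different values of $k$ give nonhomothetic metrics. Hence the number of positively curved non-Einstein shrinkers on $\HP^n$ tends to infinity with $n$. None of them is K\"ahler, since $b_2(\HP^n)=0$.

\begin{theorem}[Unbounded diameter]\label{thm:diameter}
For every $K>0$ there is a compact simply connected seven-dimensional Ricci shrinker with $\lambda=1/2$ and $\Ric>0$ whose diameter and maximal scalar curvature both exceed $K$.
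\end{theorem}

Products with spheres give the same conclusion in every dimension at least nine. These examples are collapsed, so they do not decide whether an entropy bound controls the diameter. We do not compute $n_k$, and neither theorem addresses dimension four.

The following formal calculation explains the construction; it is not used in the proofs. Put $\Phi=\frac12g-\Ric-\nabla^2f$ and deform $N^m\times\R^d$ by $tv_*$, where $v_*=(|\vec x|^2-2d)g_N$. By \cite[Theorem~4.1]{FL}, the quadratic term of $\Phi$ pairs with $v_*$ to give $-2t^2\|v_*\|^2$. Now take $N=\HP^{n-k}$ and replace the product by the sum of $k$ tautological bundles. The curvature of this bundle lowers the Ricci curvature along $N$ by about $3|\vec x|^2/(2m^2)$. The two contributions cancel when
\[
 2t^2=\frac3{2m^2},\qquad\text{that is,}\qquad t=\pm\frac{\sqrt3}{2m}.
\]
For the negative root, $N$ shrinks as $|\vec x|$ grows, and the manifold closes up to $\HP^n$.

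The actual proof is global. In large dimensions the quotients of ellipsoids
\begin{equation}\label{eq:ellipsoid}
 \{(Z,W)\in\HH^k\times\HH^{n+1-k}:a|Z|^2+|W|^2=1\}/\Sp(1),\qquad a>0,
\end{equation}
are approximate shrinkers, and all have positive sectional curvature. We correct them in a Banach algebra of power series, where the principal operator has an inverse of norm $O(1/n)$. One scalar equation remains, of the form
\[
 (a-1)(a^2-3)=O(1/n).
\]
The root $a=1$ corresponds to the symmetric metric. The root $a=\sqrt3$ gives Theorem~\ref{thm:main}.

Cohomogeneity one equations associated with Hopf fibrations were studied by B\"ohm \cite{Bohm} for Einstein metrics, and by Dancer--Hall--Wang \cite{DHW} and Wink \cite{Wink} for solitons. Theorem~\ref{thm:diameter} combines the cancellation above with two known ingredients: the two-dimensional orbifold solitons of \cite{Ham,Wu}, and the idea of Wang--Ziller \cite{WZil} of varying the slope of a torus bundle.

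Section~\ref{sec:equations} reduces the problem on $\HP^n$ to three ordinary differential equations, and Section~\ref{sec:solution} solves them. Section~\ref{sec:curvature} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:diameter} proves Theorem~\ref{thm:diameter} and uses only Lemma~\ref{lem:cohom} from the earlier sections.

\section{Invariant shrinkers on quaternionic projective space}\label{sec:equations}

\subsection{The cohomogeneity one equations}

The following form of the soliton equation is standard; see \cite{DW}.

\begin{lemma}\label{lem:cohom}
Let $g=\dd r^2+g_r$, where the $g_r$ are invariant metrics on a compact homogeneous space. Suppose that $S=\frac12g_r^{-1}\partial_rg_r$ is divergence-free with respect to $g_r$. For $f=f(r)$ put $\xi=\Tr S-f_r$. Then $\Delta_f=\partial_r^2+\xi\partial_r$ on functions of $r$, and \eqref{eq:shrinker} is equivalent to
\begin{equation}\label{eq:cohom}
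 \partial_rS+\xi S=\Ric_{g_r}-\lambda\operatorname{Id},
 \qquad \xi_r+\Tr S^2=-\lambda.
\end{equation}
\end{lemma}
\begin{proof}
Along the orbits, $\Ric_g=\Ric_{g_r}-\partial_rS-(\Tr S)S$ and $\nabla^2f=f_rS$ as endomorphisms. In the normal direction they equal $-\partial_r\Tr S-\Tr S^2$ and $f_{rr}$. The mixed Ricci terms vanish by the Codazzi equation.
\end{proof}

\subsection{Invariant metrics}

Fix $k\ge1$, let $n\ge k+2$, and set
\[
 d=4k,\qquad l=d-4,\qquad m=4(n-k).
\]
We regard $\HP^n$ as the unit sphere in $\HH^k\times\HH^{n+1-k}$ modulo right multiplication by $\Sp(1)$. On this sphere put $x=|Z|^2\in[0,1]$ and $\langle Z,\dd Z\rangle=\sum\bar Z_i\,\dd Z_i$. A prime denotes $\dd/\dd x$.

\begin{definition}
A \emph{profile with parameter} $a>0$ is a triple $(u,v,w)$ of positive real analytic functions on $[0,1]$ with $u(0)=v(0)=w(0)=1/a$. Its metric $g$ on $\HP^n$ is the quotient of the following metric on the unit sphere:
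\begin{equation}\label{eq:ghat}
 \hat g=|\dd W|^2+w|\dd Z|^2
 +\frac{v-w}x\,|\operatorname{Im}\langle Z,\dd Z\rangle|^2
 +\frac{u-w}x\,(\operatorname{Re}\langle Z,\dd Z\rangle)^2.
\end{equation}
\end{definition}

The coefficients in \eqref{eq:ghat} are analytic on $[0,1]$. The tensor is positive definite, since it multiplies the radial, Hopf-vertical and Hopf-horizontal parts of $|\dd Z|^2$ by $u$, $v$ and $w$. It is invariant under $\Sp(1)$ and under $\Sp(k)\times\Sp(n+1-k)$. Hence $g$ is a smooth invariant metric on all of $\HP^n$. The constant profile gives \eqref{eq:ellipsoid}. When $k=1$ the function $w$ does not affect $g$, but we retain it to treat all $k$ together.

Introduce the abbreviations
\begin{equation}\label{eq:abbrev}
 B=1-x,\qquad U=x+Bu,\qquad V=B+xv,\qquad
 \rho=\frac xU,\qquad \sigma=\frac{xv}V.
\end{equation}
A principal orbit is $(\mathbb S^{d-1}\times\mathbb S^{m+3})/\Sp(1)$. It fibers over $\HP^{n-k}\times\HP^{k-1}$. Let $g_1,g_2$ be the metrics induced on these two factors by the unit spheres. The fiber is the diagonal quotient of two round three-spheres with squared radii $B$ and $xv$. It is therefore round, with squared radius $(B^{-1}+(xv)^{-1})^{-1}=B\sigma$. On $\{0<x<1\}$ we obtain
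\begin{equation}\label{eq:polar}
 g=\frac{\dd x^2}G+A\,g_{\mathbb S^3}+B\,g_1+C\,g_2,
 \qquad G=4B\rho,\quad A=B\sigma,\quad C=xw.
\end{equation}

The principal isotropy group $\Sp(1)\times\Sp(n-k)\times\Sp(k-1)$ acts on the summands $\operatorname{Im}\HH$, $\HH^{n-k}$ and $\HH^{k-1}$ by inequivalent nontrivial irreducible representations; the last is absent if $k=1$. Thus every invariant one-form vanishes, Lemma~\ref{lem:cohom} applies, and the Ricci tensor of an orbit is diagonal.

The fibers are totally geodesic, and the integrability tensor is the sum of those of the two Hopf fibrations. Since $\Ric_{g_1}=(m+8)g_1$ and $\Ric_{g_2}=(l+8)g_2$, O'Neill's formulas \cite[Chapter~9]{Besse} give the Ricci eigenvalues of an orbit:
\begin{equation}\label{eq:orbit}
 r_A=\frac2A+\frac{mA}{B^2}+\frac{lA}{C^2},\qquad
 r_B=\frac{m+8}B-\frac{6A}{B^2},\qquad
 r_C=\frac{l+8}C-\frac{6A}{C^2}.
\end{equation}

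\subsection{Reduction to three equations}

For a profile with parameter $a$, define
\begin{equation}\label{eq:L}
 \begin{gathered}
 \lambda=m+8+da,\qquad D_0=daB-8x+6\sigma-2\rho,\qquad D=D_0-mx,\\
 \cL=2B\rho\,\partial_x^2+D\,\partial_x.
 \end{gathered}
\end{equation}
Also put
\[
 \alpha=1+xB\frac{v'}v,\qquad \beta=1-xB\frac{u'}u,\qquad
 \gamma=1+x\frac{w'}w,\qquad H=\frac{da+6\sigma-2/U}x,
\]
and
\begin{align}
 \cR_u&=H-\frac6V
 +\frac1B\left[\frac{2\beta}U-\frac{2\beta^2}{U^2}
   +\frac6{uV}\Bigl(U+\alpha-\frac{2Uv\alpha}V\Bigr)\right]
 -\frac1{xu}\left(\frac{3\alpha^2}{V^2}+l\gamma^2-\frac{u^2\beta^2}{U^2}\right),
 \label{eq:Ru}\\
 \cR_v&=-H+\frac1B\left[2-6\sigma+\frac2\sigma+\frac{2v\alpha^2}{UV}\right]
 +\frac{lv}{xw^2},\label{eq:Rv}\\
 \cR_w&=-H+\frac{l+8}{xw}-\frac{6Bv}{xVw^2},\label{eq:Rw}\\
 \cR_f&=\frac BU\left(\frac{u\beta}U+\frac{3\alpha}V+l\gamma\right)-4\rho-D_0.
 \label{eq:Rf}
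\end{align}
The point of these variables is that \eqref{eq:Ru}--\eqref{eq:Rf} do not contain $m$.

\begin{proposition}\label{prop:reduction}
Suppose that a profile satisfies
\begin{equation}\label{eq:system}
 \cL\log u=\cR_u,\qquad \cL\log v=\cR_v,\qquad \cL\log w=\cR_w
\end{equation}
on $(0,1)$. Then its metric satisfies \eqref{eq:shrinker} on $\HP^n$, with $\lambda$ as in \eqref{eq:L} and a smooth potential $f=f(x)$ given by
\begin{equation}\label{eq:potential}
 f'=\frac m2(u-1)+\frac{U\cR_f}{2xB}.
\end{equation}
\end{proposition}
\begin{proof}
Differentiating \eqref{eq:abbrev} gives
\begin{equation}\label{eq:derivatives}
 1-\sigma=\frac BV,\quad 1-\rho=\frac{Bu}U,\quad
 \frac{\sigma'}\sigma=\frac\alpha{xV},\quad
 \frac{\rho'}\rho=\frac{u\beta}{xU},\quad \frac{C'}C=\frac\gamma x.
\end{equation}
We have $\cR_f(0)=a(4+l)-da=0$ and $\cR_f(1)=-4+4=0$. Hence \eqref{eq:potential} defines an analytic function on $[0,1]$, and thus a smooth function on $\HP^n$. By \eqref{eq:polar} and \eqref{eq:derivatives},
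\[
 \tfrac12\Delta x
 =\frac G4\left(\frac{G'}G+\frac{3A'}A+\frac{mB'}B+\frac{lC'}C\right)
 =D+m(x-\rho)+\cR_f=D+\tfrac12Gf'.
\]
Therefore $\Delta_f=2\cL$ on functions of $x$.

The tangential equations in \eqref{eq:cohom} now read $\cL\log A=r_A-\lambda$, and likewise for $B$ and $C$. Directly from \eqref{eq:L},
\begin{equation}\label{eq:logs}
 \cL\log B=\frac{m+8-6\sigma}B-\lambda=r_B-\lambda,
 \qquad \cL\log x=H-\lambda.
\end{equation}
Thus the equation for $B$ always holds, and the equation for $C$ is $\cL\log w=\cR_w$. After subtracting the equation for $B$, the equation for $A$ becomes
\begin{equation}\label{eq:sigma}
 \cL\log\sigma=\frac{1-\sigma}B\left(\frac2\sigma-m-6\right)+\frac{lB\sigma}{C^2}.
\end{equation}

For the normal equation, use $\partial_r=\sqrt G\,\partial_x$ and $\xi=(2D-G'/2)/\sqrt G$. Then
\[
 \xi_r=2D'-\cL\log G-\frac G4\Bigl(\frac{G'}G\Bigr)^2,\qquad
 \Tr S^2=\frac G4\left(3\Bigl(\frac{A'}A\Bigr)^2+\frac m{B^2}
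 +l\Bigl(\frac{C'}C\Bigr)^2\right).
\]
Substitute $G=4B\rho$, $A=B\sigma$ and $D'=-\lambda+6\sigma'-2\rho'$. By \eqref{eq:logs}, the normal equation is equivalent to
\begin{equation}\label{eq:rho}
 \begin{split}
 \cL\log\rho={}&-\frac{(m+2)(1-\rho)+6(1-\sigma)}B
 +12\sigma'-2\rho'-6\rho\frac{\sigma'}\sigma\\
 &+B\rho\left(3\Bigl(\frac{\sigma'}\sigma\Bigr)^2
 +l\Bigl(\frac{C'}C\Bigr)^2-\Bigl(\frac{\rho'}\rho\Bigr)^2\right).
 \end{split}
\end{equation}

If $0<\omega<1$ and $\zeta=\log\frac\omega{1-\omega}$, the chain rule gives
\[
 \cL\zeta=\frac{\cL\log\omega}{1-\omega}+2B\rho\,\omega\,(\zeta')^2.
\]
For $\omega=\sigma$ one has $\zeta=\log(xv/B)$ and $\zeta'=\alpha/(xB)$. For $\omega=\rho$ one has $\zeta=\log(x/(Bu))$ and $\zeta'=\beta/(xB)$. Together with \eqref{eq:logs}, this yields
\begin{align*}
 \cL\log v&=-H+\frac{m+8-6\sigma}B+\frac{2v\alpha^2}{BUV}
 +\frac{\cL\log\sigma}{1-\sigma},\\
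 \cL\log u&=H-\frac{m+8-6\sigma}B-\frac{2\beta^2}{BU^2}
 -\frac{\cL\log\rho}{1-\rho}.
\end{align*}
Insert the right sides of \eqref{eq:sigma} and \eqref{eq:rho}, and use \eqref{eq:derivatives}. The terms containing $m$ cancel, leaving $\cR_v$ and $\cR_u$. So \eqref{eq:sigma} and \eqref{eq:rho} are equivalent to the equations for $v$ and $u$ in \eqref{eq:system}. This proves \eqref{eq:shrinker} on $\{0<x<1\}$, and hence everywhere by continuity.
\end{proof}

\section{Solving the equations in large dimensions}\label{sec:solution}

\subsection{The obstruction at the singular orbit}

For a profile and $i\in\{u,v,w\}$, write $E_i=\cL\log i-\cR_i$ for the error in \eqref{eq:system}. Let $u_1,v_1,w_1$ be the derivatives of $\log u,\log v,\log w$ at $x=0$.

\begin{lemma}\label{lem:obstruction}
For every profile, $\cR_u$, $\cR_v$ and $\cR_w$ extend analytically to $[0,1]$. The three errors have the same value at $x=0$, namely
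\begin{equation}\label{eq:obstruction}
 E_u(0)=E_v(0)=E_w(0)=\frac2a(a-1)(a^2-3)+2a(u_1+3v_1+lw_1).
\end{equation}
\end{lemma}
\begin{proof}
At $x=1$ we have $U=\sigma=\alpha=\beta=1$ and $V=v$. The square brackets in \eqref{eq:Ru} and \eqref{eq:Rv} vanish there, so there is no pole at $x=1$.

At $x=0$ the following expansions hold up to $O(x^2)$:
\[
 \begin{gathered}
 aU=1+(a-1+u_1)x,\qquad V=1-(1-a^{-1})x,\qquad \gamma=1+w_1x,\\
 \frac\alpha V=1+(v_1+1-a^{-1})x,\qquad \frac{u\beta}U=1-(a-1+u_1)x.
 \end{gathered}
\]
Moreover $2/(B\sigma)=2/(xv)+2/B$, and
\[
 H=\frac{(l+2)a}x+H_0+O(x),\qquad H_0=\frac6a+2a(a-1+u_1).
\]
The residues of $\cR_u$, $\cR_v$ and $\cR_w$ are respectively
\[
 (l+2)a-(l+2)a,\qquad -(l+2)a+2a+la,\qquad -(l+2)a+(l+8)a-6a,
\]
all of which vanish. The constant terms are
\begin{align*}
 \cR_u(0)&=6-\frac6a+2a-2a^2+(l+2)au_1-6av_1-2law_1,\\
 \cR_v(0)&=6-H_0+(l-2)av_1-2law_1,\\
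 \cR_w(0)&=6-H_0-6av_1+(4-l)aw_1.
\end{align*}
Finally $\cL=(l+4)a\,\partial_x$ at $x=0$. Subtracting gives \eqref{eq:obstruction} in each case.
\end{proof}

\subsection{A uniform inverse}

Let $\cA$ be the Banach algebra of real power series $\phi=\sum_{j\ge0}\phi_jx^j$ with finite norm
\[
 \|\phi\|=\sum_{j\ge0}|\phi_j|\,(6/5)^j.
\]
It embeds continuously in every $C^j[0,1]$. The difference quotients
\[
 J_0\phi=\frac{\phi-\phi(0)}x,\qquad J_1\phi=\frac{\phi-\phi(1)}{x-1}
\]
have norms at most $5/6$ and $5$, as one checks on monomials. From now on $a$ lies in $I=[5/3,7/4]$, which contains $\sqrt3$ in its interior. Then
\begin{equation}\label{eq:nine}
 \|(a-1)x\|\le\frac9{10}.
\end{equation}
Write $U_a=a^{-1}(1+(a-1)x)$ for the function $U$ of the constant profile.

\begin{lemma}\label{lem:inverse}
For $m\ge1$ and $a\in I$, the operator $T=mU_a-2B\partial_x$ has a right inverse $T^{-1}:\cA\to\cA$. It depends continuously on $a$ and satisfies $\|T^{-1}\|\le18/m$.
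\end{lemma}
\begin{proof}
Let $\Lambda=m/a+2x\partial_x$, so that $\Lambda x^j=(m/a+2j)x^j$ and $\|\Lambda^{-1}\|\le a/m$. The operator $K=(T-\Lambda)\Lambda^{-1}$ is given by
\[
 Kx^j=\frac{(m/a)(a-1)x^{j+1}-2jx^{j-1}}{m/a+2j}.
\]
By \eqref{eq:nine},
\[
 \|Kx^j\|\le\frac{\frac9{10}\,(m/a)+\frac56\,(2j)}{m/a+2j}\,\|x^j\|
 \le\frac9{10}\|x^j\|.
\]
Thus $\|K\|\le9/10$, and $T^{-1}=\Lambda^{-1}(1+K)^{-1}$ is a right inverse of norm at most $10a/m$. Both $\Lambda^{-1}$ and $K$ are norm continuous in $a$.
\end{proof}

\subsection{Existence}

In this subsection and in Section~\ref{sec:curvature}, the constants $c_j$ and all implied constants depend only on $k$.

\begin{proposition}\label{prop:existence}
For all sufficiently large $m$, the system \eqref{eq:system} has a solution $(u,v,w)\in\cA^3$ which is a profile and satisfies
\begin{equation}\label{eq:close}
 \|u-3^{-1/2}\|+\|v-3^{-1/2}\|+\|w-3^{-1/2}\|=O(1/m).
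\end{equation}
Uniformly on $[0,1]$, its potential satisfies
\begin{equation}\label{eq:fprime}
 f'=-\frac m2\bigl(1-3^{-1/2}\bigr)+O(1).
\end{equation}
\end{proposition}
\begin{proof}
Given $a\in I$ and $z=(z_u,z_v,z_w)\in\cA^3$, define a profile by
\[
 u=a^{-1}\exp\int_0^xz_u,
\]
and similarly for $v$ and $w$. For $\|z\|\le1$, these functions differ from $1/a$ by $O(\|z\|)$ in $\cA$. We have
\[
 U=U_a+B(u-a^{-1}),\qquad V=1-(1-a^{-1})x+x(v-a^{-1}).
\]
By \eqref{eq:nine} and a Neumann series, there is $\epsilon>0$ such that $U$ and $V$ have uniformly bounded inverses in $\cA$ when $\|z\|\le\epsilon$.

Each $xB\cR_i$, $i\in\{u,v,w\}$, is a polynomial in $x$, $a$, $z$, $u^{\pm1}$, $v^{\pm1}$, $w^{\pm1}$, $U^{-1}$ and $V^{-1}$. By Lemma~\ref{lem:obstruction} it vanishes at $x=0$ and $x=1$, so $\cR_i=-J_0J_1(xB\cR_i)$. Consequently
\[
 Q_i(a,z)=U(D_0z_i-\cR_i)
\]
defines a smooth map from $I\times\{\|z\|\le\epsilon\}$ to $\cA$. It is bounded together with its first derivative, and it is independent of $m$. Since $U\rho=x$,
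\begin{equation}\label{eq:UE}
 UE_i=x\,(2Bz_i'-mUz_i)+Q_i(a,z).
\end{equation}

We first arrange that each $UE_i$ is constant. By \eqref{eq:UE}, this means $mUz_i-2Bz_i'=J_0Q_i$. It holds at any fixed point of
\[
 \Psi_a(z)_i=T^{-1}\bigl(J_0Q_i(a,z)-mB(u-a^{-1})z_i\bigr).
\]
For $\|z\|\le\epsilon$, Lemma~\ref{lem:inverse} gives
\[
 \|\Psi_a(z)\|\le c_1(\|z\|^2+m^{-1}),\qquad
 \|\mathrm D\Psi_a(z)\|\le c_1(\|z\|+m^{-1}).
\]
For large $m$, the map $\Psi_a$ therefore preserves the ball $\|z\|\le2c_1/m$ and has Lipschitz constant at most $1/2$ there. Its fixed point $z(a)$ depends continuously on $a\in I$.

By Lemma~\ref{lem:obstruction}, the three constants $UE_i$ coincide. They equal $\mathcal E(a)/a$, where $\mathcal E$ is continuous and
\[
 \mathcal E(a)=\frac2a(a-1)(a^2-3)+O(1/m)
\]
uniformly on $I$. For large $m$ this function has opposite signs at the endpoints of $I$. It thus has a zero, and every zero satisfies $a=\sqrt3+O(1/m)$. At a zero all three errors vanish identically. This proves \eqref{eq:system} and \eqref{eq:close}.

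Finally, $\cR_f$ is bounded in $\cA$ and vanishes at both endpoints. Hence $\cR_f/(xB)$ is bounded in $\cA$, and \eqref{eq:fprime} follows from \eqref{eq:potential} and \eqref{eq:close}.
\end{proof}

\section{Positive sectional curvature}\label{sec:curvature}

\subsection{The limiting ellipsoid}

\begin{lemma}\label{lem:ellipsoid}
The metric of the constant profile with $a=\sqrt3$ satisfies $1/\sqrt3\le\sec\le4\sqrt3$.
\end{lemma}
\begin{proof}
Let $p=(Z,W)$ be a point of the ellipsoid in \eqref{eq:ellipsoid}. In these coordinates $x=a|Z|^2$. Then
\[
 |p|^2=1-(1-a^{-1})x,\qquad \nu^2:=a^2|Z|^2+|W|^2=1+(a-1)x.
\]
The second fundamental form is the restriction of $\nu^{-1}(a|\dd Z|^2+|\dd W|^2)$. By the Gauss equation, the sectional curvatures of the ellipsoid lie in $[\nu^{-2},a^2\nu^{-2}]$.

The vertical space has the orthogonal basis $pe$, $e\in\{\mathbf i,\mathbf j,\mathbf k\}$, whose elements have length $|p|$. For orthonormal horizontal fields $X,Y$ we have $\langle\nabla_XY,pe\rangle=-\langle Y,Xe\rangle$. By O'Neill's formula, passing to the quotient increases the curvature by
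\[
 \frac3{|p|^2}\sum_e\langle Y,Xe\rangle^2\in\left[0,\frac3{|p|^2}\right].
\]
Therefore
\[
 \frac1a\le\sec\le\frac{a^2}{1+(a-1)x}+\frac3{1-(1-a^{-1})x}.
\]
The right side is convex in $x$. For $a=\sqrt3$ its values at $x=0$ and $x=1$ are $6$ and $4\sqrt3$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For large $n$, Propositions~\ref{prop:reduction} and~\ref{prop:existence} give a smooth invariant shrinker $(g,f)$ on $\HP^n$. By \eqref{eq:fprime}, $f'<0$ on $[0,1]$. Hence the minimum set of $f$ is $\{x=1\}=\HP^{k-1}$. If $g$ were Einstein, then $\Delta f$ would be constant, and so would $f$. Thus $g$ is not Einstein.

It remains to estimate the curvature uniformly in $n$. Consider a two-plane at $[Z:W]$, spanned by the images of $(Z_1,W_1)$ and $(Z_2,W_2)$. After applying an element of $\Sp(n+1-k)$, we may assume that $W,W_1,W_2$ lie in a fixed subspace $\HH^3$. The plane is then tangent to the projective space $\HP^{k+2}$ of $\HH^k\times\HH^3$. This submanifold is totally geodesic, because it is a component of the fixed set of the reflection in $\HH^k\times\HH^3$. Its induced metric is given by \eqref{eq:ghat} with the same profile.

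By \eqref{eq:close} and the boundedness of $J_0$, the coefficients $w$, $(v-w)/x$ and $(u-w)/x$ differ from $3^{-1/2}$, $0$ and $0$ by $O(1/m)$ in $C^2[0,1]$. On the fixed manifold $\HP^{k+2}$, the induced metric is therefore $O(1/m)$-close in $C^2$ to the metric of Lemma~\ref{lem:ellipsoid}. This proves \eqref{eq:pinching}.
\end{proof}

\section{Compact shrinkers of large diameter}\label{sec:diameter}

Throughout this section $\lambda=1/2$, and the notation of Sections~\ref{sec:equations}--\ref{sec:curvature} is not retained, apart from $S$ and $\xi$. We start from the product of a long two-dimensional soliton having two cone points with a homogeneous Einstein five-manifold. Twisting produces a four-parameter family of solutions, and a dense set of parameters gives smooth compact manifolds.

\subsection{Torus bundles}

Let $\Lambda=j^{-1}\mathbb Z^2$ for a positive integer $j$. Let $g_i$ and $\omega_i$, $i=1,2$, be the metrics and area forms of two unit two-spheres. There is a principal $\R^2/2\pi\Lambda$-bundle $P\to\mathbb S^2\times\mathbb S^2$ with a connection $(\theta_1,\theta_2)$ such that
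\[
 \dd\theta_1=\omega_1-\omega_2,\qquad \dd\theta_2=\omega_1+\omega_2.
\]
For $\delta>0$ consider on $(0,1)\times P$ the metric
\begin{equation}\label{eq:torus-metric}
 g=\frac{\dd t^2}\Theta+\delta^2\Theta\,\theta_1^2
 +h^2(\theta_2+\delta\chi\theta_1)^2+b_1^2g_1+b_2^2g_2.
\end{equation}
Its coefficients and the potential $f$ depend only on $t$, and a dot denotes $\dd/\dd t$. Put $\epsilon_1=1$, $\epsilon_2=-1$, and
\[
 \begin{gathered}
 h^2=\tfrac89e^{p_0},\qquad b_i^2=\tfrac43e^{p_i},\qquad
 q_i=1+\epsilon_i\delta\chi,\\
 \kappa=\dot f-\tfrac12\dot p_0-\dot p_1-\dot p_2,\qquad
 L=\Theta\,\partial_t^2+(\dot\Theta-\kappa\Theta)\,\partial_t.
 \end{gathered}
\]
All sums below run over $i=1,2$.

\begin{lemma}\label{lem:torus}
The pair $(g,f)$ satisfies \eqref{eq:shrinker} if
\begin{gather}
 \dot\kappa=\tfrac14\dot p_0^2+\tfrac12\sum\dot p_i^2+\tfrac12\delta^2\sum b_i^{-4},
 \label{eq:kappa}\\
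 h\dot\chi=F,\qquad
 \dot F+(\tfrac12\dot p_0-\kappa)F=\delta h\sum\epsilon_iq_ib_i^{-4},
 \label{eq:chi}\\
 \ddot\Theta-\kappa\dot\Theta-\delta^2\Theta\sum b_i^{-4}=-1-F^2,
 \label{eq:Theta}
\end{gather}
and
\begin{equation}\label{eq:p}
 \begin{split}
 Lp_0&=\tfrac12\sum q_i^2e^{p_0-2p_i}-1+F^2,\\
 Lp_i&=\tfrac32e^{-p_i}-\tfrac12q_i^2e^{p_0-2p_i}-1
 -\tfrac9{16}\delta^2\Theta e^{-2p_i},\qquad i=1,2.
 \end{split}
\end{equation}
\end{lemma}
\begin{proof}
The group $\mathrm{SU}(2)^2\times T^2$ acts transitively on $P$. The horizontal part of the invariant form $\operatorname{div}S$ vanishes by isotropy. If $K$ is a Killing field of the torus, so is $SK$, and hence $(\operatorname{div}S)(K)=\operatorname{div}(SK)=0$. Thus Lemma~\ref{lem:cohom} applies.

Put $\varphi=\sqrt\Theta$, so that $\partial_r=\varphi\,\partial_t$. Let $X=\varphi_r/\varphi$, $Y=h_r/h$ and $F=h\dot\chi$. Then $\xi=X-\kappa\varphi$ and $\Delta_f=L$. In the orthonormal coframe $\delta\varphi\theta_1$, $h(\theta_2+\delta\chi\theta_1)$, the vertical blocks of $S$ and $\partial_rS$ are
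\[
 \begin{pmatrix}X&F/2\\F/2&Y\end{pmatrix},\qquad
 \begin{pmatrix}X_r+\frac12F^2&\frac12(F_r+F(Y-X))\\
 \frac12(F_r+F(Y-X))&Y_r-\frac12F^2\end{pmatrix}.
\]
In the same frame, the curvature of the bundle is $\sum n_i\omega_i$, where $n_i=(\epsilon_i\delta\varphi,hq_i)$. By O'Neill's formulas, the Ricci tensor of an orbit has vertical block $\frac12\sum b_i^{-4}n_i\otimes n_i$, horizontal eigenvalues $b_i^{-2}-\frac12|n_i|^2b_i^{-4}$, and no mixed terms.

The $(1,1)$ and $(1,2)$ entries of the tangential equation in \eqref{eq:cohom} are now \eqref{eq:Theta} and \eqref{eq:chi}. Its $(2,2)$ entry and its horizontal part are \eqref{eq:p}. The difference between the normal equation and the $(1,1)$ entry is \eqref{eq:kappa}, multiplied by $\Theta$.
\end{proof}

\subsection{The linearized operator}

For $\delta=0$, $p=0$, $F=0$ and constant $\kappa=\kappa_0>0$, the system is solved by
\begin{equation}\label{eq:football}
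 \Theta_0=\frac1{\kappa_0}\left(t-\frac{e^{\kappa_0t}-1}{e^{\kappa_0}-1}\right).
\end{equation}
This function is strictly concave and has simple zeros at $t=0,1$. Let $\nu$ be the probability measure on $[0,1]$ proportional to $e^{-\kappa_0t}\dd t$. Let $\bar t$ be its mean, and put $\phi=t-\bar t$. The function $\dot\Theta_0-\kappa_0\Theta_0$ has derivative $-1$ and mean zero. It therefore equals $-\phi$, and $L$ becomes
\[
 L_0=\Theta_0\partial_t^2-\phi\,\partial_t.
\]
Let $\mathcal X$ be the Banach space of functions $p\in C^1[0,1]$ with $t(1-t)\dot p\in C^1[0,1]$.

\begin{lemma}\label{lem:spectrum}
For $\mu\in\R$, the operator $L_0+\mu:\mathcal X\to C^0[0,1]$ is Fredholm of index zero and symmetric with respect to $\nu$. It is invertible for $\mu<1$, $\mu\ne0$. For $\mu=1$ its kernel is spanned by $\phi$.
\end{lemma}
\begin{proof}
We have $L_0p=e^{\kappa_0t}\partial_t(\Theta_0e^{-\kappa_0t}\dot p)$, which gives symmetry. Direct integration shows that the kernel of $L_0$ consists of the constants and its range of the functions of mean zero. The inclusion $\mathcal X\subset C^0$ is compact, so $L_0+\mu$ has index zero.

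Suppose $L_0p=-\mu p$. Differentiating gives
\[
 \partial_t(\Theta_0^2e^{-\kappa_0t}\ddot p)=(1-\mu)\Theta_0e^{-\kappa_0t}\dot p.
\]
Multiply by $\dot p$ and integrate. There are no boundary terms, since $\Theta_0\ddot p$ is bounded. Thus
\[
 \int\Theta_0^2\ddot p^2\,\dd\nu=(\mu-1)\int\Theta_0\dot p^2\,\dd\nu.
\]
So $p$ is constant if $\mu<1$ and affine if $\mu=1$. Since $L_0\phi=-\phi$, the remaining assertions follow.
\end{proof}

Pairing $L_0\phi=-\phi$ with $\phi^2$ gives
\begin{equation}\label{eq:cubic}
 \int\phi^3\,\dd\nu=2\int\Theta_0\phi\,\dd\nu.
\end{equation}
As $\kappa_0\to\infty$, the moments of $\kappa_0t$ converge to those of the exponential distribution. Hence $\kappa_0^3\int\phi^3\,\dd\nu\to2$. Fix $\kappa_*$ so large that \eqref{eq:cubic} is positive at $\kappa_0=\kappa_*$.

\subsection{The twisted family}

\begin{proposition}\label{prop:family}
For $(\delta,\kappa_0,\chi_0,\eta)$ near $(0,\kappa_*,0,0)$, the system \eqref{eq:kappa}--\eqref{eq:p} has a solution, smooth on $[0,1]$, with
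\begin{equation}\label{eq:data}
 \kappa(0)=\kappa_0,\qquad \chi(0)=\chi_0,\qquad F(0)=\delta\eta,\qquad
 \Theta(0)=\Theta(1)=0.
\end{equation}
The functions $p\in\mathcal X^3$, $\kappa,\chi,F\in C^1$ and $\Theta\in C^2$ depend smoothly on the parameters, and $p=0$ when $\delta=0$. Moreover, $\Theta$ is positive on $(0,1)$ and has simple zeros at the endpoints.
\end{proposition}
\begin{proof}
Given $p\in\mathcal X^3$ and the parameters, solve \eqref{eq:kappa}, \eqref{eq:chi} and \eqref{eq:Theta} in turn with the data \eqref{eq:data}. These are an integration, a linear initial value problem, and a linear Dirichlet problem. By the maximum principle the last has a unique solution, which is positive on $(0,1)$ and has simple zeros. The solutions depend smoothly on $p$ and on the parameters.

Let $\mathcal F(p)\in(C^0)^3$ be the left side minus the right side of \eqref{eq:p}. It is smooth in $p$ and in the parameters, because $\Theta/(t(1-t))\in C^1$. At $p=0$ and $\delta=0$, for all values of the other parameters,
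\[
 \mathcal F=0,\qquad \partial_\delta\mathcal F=\chi_0(0,1,-1),\qquad
 \mathrm D_p\mathcal F=L_0-\mathcal M,\qquad
 \mathcal M=\begin{pmatrix}1&-1&-1\\-\frac12&-\frac12&0\\-\frac12&0&-\frac12\end{pmatrix}.
\]
The matrix $\mathcal M$ has eigenvectors $(1,1,1)$, $(0,1,-1)$ and $(4,-1,-1)$, with eigenvalues $-1$, $-\frac12$ and $\frac32$. It is symmetric for the pairing
\[
 \langle p,\tilde p\rangle=\int(p_0\tilde p_0+2p_1\tilde p_1+2p_2\tilde p_2)\,\dd\nu.
\]
By Lemma~\ref{lem:spectrum}, the kernel of $L_0-\mathcal M$ is spanned by $e=\phi\,(1,1,1)$, and its range is $e^\perp$. Note that $\partial_\delta\mathcal F$ also lies in $e^\perp$.

Let $\Pi$ be the orthogonal projection onto $e^\perp$. The preceding facts show that
\[
 \mathcal G(y)=\delta^{-1}\,\Pi\mathcal F(\delta y)
 +\delta^{-2}\langle\mathcal F(\delta y),e\rangle\,e
\]
extends smoothly to $\delta=0$. At the parameter $(0,\kappa_*,0,0)$ it has the form
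\[
 \mathcal G(y)=(L_0-\mathcal M)y+\mathcal B(y)\,e
\]
for a smooth real function $\mathcal B$.

To evaluate $\mathcal B$ on the kernel, take $p=\delta se$ and $\chi_0=\eta=0$. Then $b_1=b_2$, so \eqref{eq:chi} gives $\chi=F=0$. Equations \eqref{eq:kappa} and \eqref{eq:Theta} give $L=L_0+O(\delta^2)$. Hence
\[
 \mathcal F(\delta se)=\delta^2\left(-\tfrac12s^2\phi^2\,(1,1,1)
 +\tfrac9{16}\Theta_0\,(0,1,1)\right)+O(\delta^3).
\]
Using \eqref{eq:cubic}, we find
\[
 \mathcal B(se)=\left(\frac98-\frac52s^2\right)\int\phi^3\,\dd\nu.
\]
This has a simple zero at $s=3/\sqrt{20}$. At $y=se$ the derivative of $\mathcal G$ is triangular with respect to $e^\perp\oplus\R e$, and its diagonal blocks are invertible. The implicit function theorem gives a smooth family of zeros $y$. Then $p=\delta y$ solves \eqref{eq:p}.

For regularity in $t$, suppose $p\in C^s$ with $s\ge1$. Then $\kappa,\chi,F\in C^s$ and $\Theta\in C^{s+2}$, so $Lp\in C^s$ by \eqref{eq:p}. Choose $\psi$ with $\dot\psi=\kappa$. For either endpoint $t_0$,
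\[
 \dot p=\frac{e^\psi}\Theta\int_{t_0}^te^{-\psi}Lp\;\dd t.
\]
Since the zeros of $\Theta$ are simple, $\dot p\in C^s[0,1]$. Induction gives smoothness.
\end{proof}

\subsection{Closing the manifold}

For $t_0\in\{0,1\}$ and $\delta>0$, define
\[
 s_{t_0}=\delta\dot\Theta(t_0),\qquad \tau_{t_0}=\delta\chi(t_0),\qquad
 v_{t_0}=\frac2{s_{t_0}}\,(1,-\tau_{t_0})\in\R^2.
\]

\begin{lemma}\label{lem:closing}
Suppose that $v_0$ and $v_1$ are primitive vectors of $\Lambda$. Then \eqref{eq:torus-metric} and $f$ extend smoothly to a closed manifold.
\end{lemma}
\begin{proof}
The vector $v_{t_0}$ generates a free circle action on $P$ with period $2\pi$. Attach the associated disc bundle over $P/\mathbb S^1$ at $t=t_0$. The form $\vartheta=\frac12s_{t_0}\theta_1$ is a connection for this circle action, and $\vartheta'=\theta_2+\tau_{t_0}\theta_1$ descends to $P/\mathbb S^1$.

Let $r$ be the distance to the end. Since $\Theta$ has a simple zero, $t$ is a smooth function of $r^2$, and hence so are $f$ and all the functions in Proposition~\ref{prop:family}. We have
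\[
 \delta^2\Theta\,\theta_1^2=r^2(1+r^2A_1)\vartheta^2,\qquad
 \theta_2+\delta\chi\theta_1=\vartheta'+r^2A_2\vartheta,
\]
where $A_1,A_2$ are smooth functions of $r^2$. The tensors $r^2$, $r^2\vartheta$ and $\dd r^2+r^2\vartheta^2$ are smooth on the disc bundle. So $g$ extends smoothly, and it is positive definite along the zero section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diameter}]
Consider the map
\begin{equation}\label{eq:open-map}
 (\delta,\kappa_0,\chi_0,\eta)\longmapsto
 \left(s_0,\ \frac{s_1}{s_0},\ \frac{\tau_0}{s_0},\ \frac{\tau_1-\tau_0}{s_0^2}\right).
\end{equation}
When $\delta=0$ we have $F=0$, so $\chi$ is constant. Hence the map extends smoothly to $\delta=0$. There $\dot\Theta(0)=\bar t$ and $\dot\Theta(1)=\bar t-1$, and \eqref{eq:chi} gives $F/\delta=\eta e^{\kappa_0t}$. Along $\delta=0$, the first component therefore has differential $\bar t\,\dd\delta$, and the other three equal
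\[
 1-\frac1{\bar t},\qquad \frac{\chi_0}{\bar t},\qquad
 \frac{3\eta}{\sqrt8\,\bar t^{\,2}}\int_0^1e^{\kappa_0t}\,\dd t.
\]
Since $\dd\bar t/\dd\kappa_0=-\int\phi^2\,\dd\nu\ne0$, the map \eqref{eq:open-map} is a local diffeomorphism at $(0,\kappa_*,0,0)$.

It follows that, in every neighborhood of this point, the parameters with $\delta>0$ realize all pairs $(v_0,v_1)$ in some product $O_0\times O_1$ of nonempty open discs. Primitive vectors have density $6/\pi^2$ in the dilates of any disc. Thus both $jO_0$ and $jO_1$ contain primitive vectors of $\mathbb Z^2$ when $j$ is large. The equations do not depend on $j$. By Lemmas~\ref{lem:torus} and~\ref{lem:closing}, we obtain compact shrinkers $M_\ell$ whose parameters converge to $(0,\kappa_*,0,0)$.

Along this sequence $\Theta\to\Theta_0$ in $C^2$. By \eqref{eq:football},
\[
 \liminf_{\ell\to\infty}\operatorname{diam}M_\ell
 \ge\int_0^1\frac{\dd t}{\sqrt{\Theta_0}}\ge2\sqrt{\kappa_*}.
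\]

The Hessian of $f$ has normal component $\Theta\ddot f+\frac12\dot\Theta\dot f$ and tangential part $\sqrt\Theta\,\dot fS$. We have $p\to0$ in $\mathcal X^3$, while $\kappa\to\kappa_*$ and $F\to0$ in $C^1$. Hence the eigenvalues of $\Ric=\frac12g-\nabla^2f$ converge uniformly in $t$. Five of them tend to $\frac12$, and the other two tend to
\[
 \frac12(1-\kappa_*\dot\Theta_0)=\frac{\kappa_*e^{\kappa_*t}}{2(e^{\kappa_*}-1)}>0.
\]
For large $\ell$ we conclude that $\Ric>0$, that the diameter exceeds $\sqrt{\kappa_*}$, and that the scalar curvature at $t=1$ exceeds $\kappa_*$.

The universal cover of $M_\ell$ is compact by Myers' theorem, and its diameter is no smaller. Since $\kappa_*$ can be chosen arbitrarily large, the theorem follows.
\end{proof}

\end{document}
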